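# GOE statistics for Linial–Meshulam complexes and Erdős–Rényi graphs down to the logarithmic scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the bulk eigenvalues of the adjacency matrix of the $d$-dimensional Linial–Meshulam complex have GOE local statistics, for every $d\ge1$, whenever $np(1-p)/\log n\to\infty$. We also prove a local semicircle law down to the eigenvalue spacing and complete delocalization of the bulk eigenvectors. The order $\log n$ is optimal. For $d\ge2$ no local result was known at any density. For Erdős–Rényi graphs ($d=1$), universality was known for $np\ge(\log n)^{2+\zeta}$. In that case we also treat the critical regime $np\asymp\log n$, including values below the connectivity threshold, at every nonzero bulk energy.

## 1. Introduction

### The model

Fix $d\ge1$. Subsets of $[n]$ of size $d+1$, $d$ and $d-1$ are called *cells*, *faces* and *ridges*. There are $N=\binom nd$ faces, and all matrices are indexed by faces. We identify a cell $\tau$ with the set of its $d+1$ faces.

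Let $\partial\tau\in\{0,\pm1\}^N$ be the oriented boundary of $\tau$, let $I_\tau$ be the coordinate projection onto its faces, and put
$$B_\tau=I_\tau-(\partial\tau)(\partial\tau)^{T}.$$
Thus $(B_\tau)_{xy}=\pm1$ for distinct $x,y\in\tau$, and all other entries vanish. The adjacency matrix of the Linial–Meshulam complex [LM, MW] is
$$A=\sum_\tau \xi_\tau B_\tau,\qquad \xi_\tau\ \text{independent Bernoulli}(p).$$
For $d=1$ it is the adjacency matrix of $G(n,p)$. One has $\sum_\tau B_\tau=nP-dI$, where $P$ is an orthogonal projection [GW, Lemma 8]. Set
$$s=\frac1{d(n-d)},\qquad t=\sqrt{\frac{s}{p(1-p)}},\qquad h_\tau=t(\xi_\tau-p),\qquad H=\sum_\tau h_\tau B_\tau .$$
We study
$$X=H+fP,\qquad f=f(n)\in\mathbb R\ \text{arbitrary}.$$
The choice $f=0$ gives the centered matrix $t(A-\mathbb EA)$. The choice $f=tpn$ gives $tA+tpdI$, which is the rescaled adjacency matrix up to a scalar shift tending to zero.

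Let $\lambda_1,\dots,\lambda_N$ be the eigenvalues of $X$, let $G(z)=(X-z)^{-1}$, and let $m(z)$ be the Stieltjes transform of the semicircle law on $[-2,2]$.

### Results

**Theorem 1 (bulk universality).** *Let $d\ge1$ and $np(1-p)/\log n\to\infty$. Let $E_n\to E\in(-2,2)$ and $\nu=\frac12\sqrt{4-E^2}$. Then*
$$\sum_i\delta_{N\nu(\lambda_i-E_n)}$$
*converges in distribution, for the vague topology, to the $\mathrm{Sine}_1$ process of intensity $1/\pi$, the bulk limit of the GOE. All correlation functions converge vaguely as well.*

**Theorem 2 (critical Erdős–Rényi graphs).** *Let $d=1$ and $f\in\{0,tpn\}$, and suppose $np/\log n$ stays bounded away from $0$ and $\infty$. Then the conclusion of Theorem 1 holds for $0<|E|<2$.*

**Theorem 3 (local law and delocalization).** *Let $d\ge 1$ and $np(1-p)/\log n\to\infty$. Fix $\kappa,\delta,\zeta,D,k>0$. There is $C$ such that for large $n$, uniformly in faces $x,y$ and in $z=E+i\eta$ with $|E|\le2-\kappa$ and $1/N\le\eta\le1$,*
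$$\mathbb P\big(|G_{xy}(z)-m(z)\delta_{xy}|>\delta\big)\le C(N\eta)^{-D},\qquad \mathbb E|G_{xy}(z)|^k\le C .$$
*With probability at least $1-N^{-D}$, every unit eigenvector $v$ with eigenvalue in $[-2+\kappa,2-\kappa]$ satisfies $\|v\|_\infty^2\le N^{-1+\zeta}$.*

The order $\log n$ in Theorems 1 and 3 cannot be lowered. If $np\le(d-\zeta)\log n$, the number of faces lying in no cell of the complex tends to infinity in probability. Each such face gives a zero row of $A$, so both theorems fail at the energy $0$. We do not treat the spectral edges, nor the window $np\asymp\log n$ for $d\ge2$.

### Previous results

For $d\ge2$, Gundert and Wagner [GW] proved eigenvalue confinement. Knowles and Rosenthal [KR] proved the global semicircle law and located the spectral edges; see also [LR]. Adhikari, Kumar and Saha [AKS] treated bounded $np$. Kanazawa and Trinh [KT] proved a central limit theorem for global linear statistics. To my knowledge, no local law, delocalization theorem or result on local statistics was known, even for fixed $p$. There are two obstacles: the entries are dependent, and only about $N^{1/d}$ entries in each row can be nonzero.

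For $d=1$, bulk universality was proved for $np\gg n^{2/3}$ in [EKYY1] and for $np\ge n^\zeta$ in [HLY, LSY]. The best previous result, due to Henheik and Knowles [HK], requires $np\ge(\log n)^{2+\zeta}$. They identify $(\log n)^2$ as a natural barrier for their methods, which rest on very high probability estimates. Delocalization was known for $np\ge C\log n$ [HKM] and, away from $E=0$, in the critical regime [ADK1]. Random regular graphs, whose degrees do not fluctuate, are treated in [BH, HHW, O].

When $np/\log n$ is a small constant, the extreme eigenvalues of $G(n,p)$ have Poisson statistics [ADK2]. Theorem 2 shows that Poisson and GOE statistics then coexist in the same graph.

### Method

We regard $L=N\eta$, rather than $N$, as the large parameter. We prove failure probabilities $L^{-D}$ for individual resolvent entries and take no union bound over all faces during the induction. The key is an estimate (Lemma 5) that loses only a constant factor in probability, independent of $D$, when $\eta$ decreases by a constant factor. The induction can therefore be run down to bounded $L$, with no logarithmic loss.

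For $d\ge2$ we also need to show that a column of $G$ does not concentrate on the faces around one ridge (Lemma 6), and that joint moments of resolvent entries forget the geometry of the complex (Lemma 9). We then verify the loop equations of Bourgade and Huang [BH].

Several ideas come from earlier work: integration by parts for local laws [HKR], concentration by Stein's method [Ch], moment bounds without logarithms for Wigner matrices [CMS], the self-consistent equation for $|G_{xy}|^2$ [EKYY2], and the use of eigenvector equidistribution to prove universality [XYYY].

Two substantial results are quoted. The criterion of [BH] is stated in Section 7. The local law of [ADK1], needed only for Theorem 2, is stated in Section 5.

## 2. Preliminaries

Throughout, $z=E+i\eta$ with $|E|\le2-\kappa$ and $\eta>0$. We write $L=N\eta$ and $\widehat G=G-mI$. Constants $C$ (large) and $\gamma$ (small) depend only on $d$ and $\kappa$; further dependence is shown by subscripts. We always take $n$ large, and we note that $t\to0$ and $1/n\le Ct^2$.

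The matrix $G$ is symmetric and satisfies the Ward identity $GG^*=\operatorname{Im}G/\eta$. We use the standard bounds
$$|m|<1,\qquad |m|\le1/\eta,\qquad \eta+\operatorname{Im}m\ge\gamma,\qquad |1-m^2|\ge\gamma .$$

### The walk on faces

Write $x\sim y$ if $x\cup y$ is a cell, and let $S_{xy}=s\mathbf 1\{x\sim y\}$. The matrix $S$ is symmetric and stochastic. For disjoint faces $x,y$ we have $(S^d)_{xy}\ge s^d\ge\gamma/N$, so any two rows of $S^d$ overlap in mass at least $\gamma$. With $\operatorname{osc}\phi=\max_{x,y}|\phi_x-\phi_y|$, it follows that
$$\operatorname{osc}(S^d\phi)\le(1-\gamma)\operatorname{osc}\phi,\qquad \sum_y\Big|(S^j)_{xy}-\frac1N\Big|\le Ce^{-\gamma j},\qquad \|(I-m^2S)^{-1}\|_{\infty\to\infty}\le C. \tag{2.1}$$
For the last bound, sum the Neumann series and treat the projection onto constants separately.

For a ridge $\rho$, let $\alpha^\rho$ be the uniform probability vector on the $n-d+1$ faces containing $\rho$. Then
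$$S_{xy}\le\frac2d\sum_{\rho\subset x}\alpha^\rho_y. \tag{2.2}$$
Define
$$T_{\rho y}=\sum_b\alpha^\rho_b|G_{by}|^2 .$$

### The deterministic approximation

Let $\mathcal S[Y]=s\sum_\tau B_\tau YB_\tau$. From $B_\tau^2=dI_\tau-(d-1)B_\tau$ we get
$$\mathcal S[I]=\big(1+sd(d-1)\big)(I-P)+P/d .$$
Put $M=(fP-z-m\mathcal S[I])^{-1}$. Since $\operatorname{Im}(z+m/d)\ge\gamma$, both eigenvalues of $M$ are bounded uniformly in $f$. The eigenvalue on $\ker P$ is $m+O(1/n)$. Hence
$$M=mI+M',\qquad |M'_{xy}|\le \frac Cn\,\mathbf 1\{x=y\text{ or }x\sim y\}. \tag{2.3}$$
The resolvent identity reads
$$G=M-M(H+m\mathcal S[I])G. \tag{2.4}$$

### Integration by parts

For a function $\Phi$ of the variables $\xi$, let $\Phi^\tau$ be its value after flipping $\xi_\tau$, and let $D_\tau\Phi=(\Phi|_{\xi_\tau=1}-\Phi|_{\xi_\tau=0})/t$. The following identities are exact:
$$\mathbb E[h_\tau\Phi]=s\,\mathbb E D_\tau\Phi,\qquad D_\tau(\Phi\Psi)=(D_\tau\Phi)\Psi+\Phi^\tau D_\tau\Psi,\qquad D_\tau G=-GB_\tau G^\tau. \tag{2.5}$$
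Together with (2.4) they give
$$\mathbb E[\widehat G_{aa'}\Phi]=M'_{aa'}\mathbb E\Phi+\sum_bM_{ab}\,s\sum_{\tau\ni b}\mathbb E\Big[(B_\tau GB_\tau G^\tau-mB_\tau^2G)_{ba'}\Phi-(B_\tau G^\tau)_{ba'}D_\tau\Phi\Big]. \tag{2.6}$$
The weights $|M_{ab}|s$, summed over $b$ and $\tau\ni b$, have total mass at most $C$.

Suppose the entries of $G$ indexed by $\tau\cup\{x,y\}$ are bounded by $C$. Applying $G^\tau=G\pm tGB_\tau G^\tau$ first to the rows in $\tau$ and then to row $x$, we obtain
$$|G^\tau_{xy}-G_{xy}|\le Ct\max_{c\in\tau}|G_{cy}|. \tag{2.7}$$

### Control quantities

Fix $E$, and set
$$\varepsilon=\frac1{12d},\qquad \theta=L^{-6\varepsilon}.$$
Let $\Gamma\ge2$ be a constant depending only on $\kappa$; except for Theorem 2 one can take $\Gamma=2$. Let $G^\bullet$ stand for $G$ or any $G^\tau$. With maxima over all indices, define
$$\pi_\delta(L)=\max\mathbb P(|\widehat G_{xy}|>\delta),\qquad \mu(L)=\max\mathbb E\big[|G^\bullet_{xy}|^6\,\mathbf 1\{|G^\bullet_{xy}|>4(\Gamma+2)\}\big],$$
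$$q(L)=\max\mathbb P(T_{\rho y}>10L^{-2\varepsilon}),\qquad \mathcal E(L)=\max\mathbb E(T_{\rho y}/\theta-1)_+ ,$$
and $\beta_\delta=\pi_\delta+q+\mu$.

Call a random variable $Y$ *tame* if $|Y|$ is at most $C$ times a deterministic convex combination of products of at most six factors $|G^\bullet_{xy}|$. For tame $Y$ and any event $\mathcal B$,
$$\mathbb E[|Y|\mathbf 1_{\mathcal B}]\le C(\mathbb P(\mathcal B)+\mu). \tag{2.8}$$

**Lemma 4 (change of scale).**

1. *For $0<\delta\le1$, $\ \pi_\delta(L)\le3\pi_{\delta/2}((1+\delta/6)L)$.*
2. *For $j\ge1$, $\ \mathbb P(|G^\bullet_{xy}|>2^{j+1}(\Gamma+2))\le C\pi_\Gamma(2^jL)$. Hence $\mu(L)\le C\sum_{j\ge1}2^{6j}\pi_\Gamma(2^jL)$.*
3. *For $L\ge1$, $\ q(L)\le2\mathcal E(L^{1+\varepsilon})+\pi_1(L)$.*
4. *For $L\ge N$, $\ \mathcal E(L)=0$.*

*Proof.* Let $G_U$ be the principal block on $U=\{x,y\}$. The Ward identity gives $\|\partial_\eta G_U\|\le\|G_U\|/\eta$. So for $R\ge1$,
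$$\|G_U(\eta)\|\le R\|G_U(R\eta)\|,\qquad \|G_U(\eta)-G_U(R\eta)\|\le(R-1)\|G_U(R\eta)\|.$$
The same inequalities hold for $G^\tau$ and for $m$. The second one gives part 1.

On the event in part 2, the first inequality shows that some entry of $G^\bullet_U(2^j\eta)$ exceeds $\Gamma+2$. By (2.7), some entry of $\widehat G(2^j\eta)$ indexed by $U\cup\tau$ then exceeds $\Gamma$. This proves part 2.

For part 3, let $\eta'=L^\varepsilon\eta$ and $\alpha=\operatorname{diag}(\alpha^\rho)$. Bounding an operator norm by a Hilbert–Schmidt norm,
$$\eta'\|\alpha^{1/2}G(\eta')\|^2=\|\alpha^{1/2}\operatorname{Im}G(\eta')\alpha^{1/2}\|\le\overline T^{1/2},\qquad \overline T=\sum_b\alpha^\rho_bT_{\rho b}(\eta').$$
From $G(\eta)=G(\eta')+i(\eta-\eta')G(\eta')G(\eta)$ we get
$$T_{\rho y}(\eta)\le2T_{\rho y}(\eta')+2L^\varepsilon\,\overline T^{1/2}\operatorname{Im}G_{yy}(\eta).$$
By the inequalities of Jensen and Markov, each of $T_{\rho y}(\eta')$ and $\overline T$ exceeds $2L^{-6\varepsilon}$ with probability at most $\mathcal E(L^{1+\varepsilon})$. If neither does and $|G_{yy}(\eta)|\le2$, then $T_{\rho y}(\eta)\le10L^{-2\varepsilon}$.

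Finally, for $\eta\ge1$ we have $T_{\rho y}\le2/(n\eta^2)\le\theta$, which is part 4. ∎

## 3. Improving the bound on the entries

**Lemma 5.** *There is $C_1\ge1$ with the following property. Let $L\ge1$, $0<\delta\le1$ and $\lambda\ge1$ satisfy*
$$t+\lambda t^2+\lambda L^{-2\varepsilon}\exp(C_1\lambda t)\le\delta^2. \tag{3.1}$$
*Then*
$$\pi_{C_1\delta^2}(L)\le C\delta^{-8}\big(\beta_\delta(L)+\exp(-\lambda\delta^2)\big).$$

It is essential that $C$ does not depend on $\lambda$.

*Proof.* For $v_0\ge0$, to be chosen later, let
$$\varphi(v)=\lambda^{-1}\log\big(1+\exp(\lambda(v-v_0))\big).$$
Then $(v-v_0)_+\le\varphi(v)\le1+|v|$ and $0\le\varphi'\le\min(1,\lambda\varphi)$. We use $\varphi'\le\lambda\varphi$ on good events and $\varphi'\le1$ on bad events.

Fix faces $x,y$ and $\omega\in\{\pm1,\pm i\}$. Put $V=\operatorname{Re}(\omega\widehat G_{xy})$ and $\Phi=\varphi(V)$, and consider (2.6) for arbitrary $a,a'$.

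For the term indexed by $(b,\tau)$, the *good event* is that

- all entries of $\widehat G$ indexed by $\tau\cup\{a,a',x,y\}$ have modulus at most $\delta$, and
- $T_{\rho w}\le10L^{-2\varepsilon}$ for all $\rho\subset b$ and $w\in\{a',x,y\}$.

Since $|D_\tau\Phi|\le|D_\tau G_{xy}|$, every term in (2.6) is tame. By (2.8), the complements of the good events contribute $O(\beta_\delta)$ in total.

*The derivative terms.* Let
$$\chi=\max\{|G_{cw}|:\ c\in\tau\setminus\{b\},\ w\in\{a',x,y\}\}.$$
On the good event, $\chi\le2$. Since $B_\tau$ has zero diagonal, (2.7) gives
$$|(B_\tau G^\tau)_{ba'}|+|D_\tau G_{xy}|\le C(\chi+t).$$
Indeed, $D_\tau G_{xy}$ is a sum of terms $\pm G_{xe}G^\tau_{e'y}$ with $e\ne e'$ in $\tau$, and at least one of $e,e'$ differs from $b$.

The function $\log\varphi$ is $\lambda$-Lipschitz, so
$$|(B_\tau G^\tau)_{ba'}D_\tau\Phi|\le C\lambda(\chi+t)^2\exp\big(C\lambda t(\chi+t)\big)\Phi\le C\big(\lambda t^2+\lambda\chi^2\exp(C_1\lambda t)\big)\Phi .$$
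In the last step we distinguished $\chi\le t$ from $\chi>t$ and used $\lambda t^2\le1$. The second condition in the good event does not depend on $\tau$, and by (2.2) it implies $s\sum_{\tau\ni b}\chi^2\le CL^{-2\varepsilon}$. By (3.1), these terms contribute $O(\delta^2\mathbb E\Phi)$.

*The remaining terms.* On the good event,
$$(B_\tau GB_\tau G^\tau-mB_\tau^2G)_{ba'}=m(B_\tau\widehat GB_\tau)_{ba'}+O(\delta^2).$$
The first term on the right vanishes unless $a'\in\tau$. By (2.3), the pairs $(b,\tau)$ with $a'\in\tau$ have total weight $O(1/n)$, apart from those with $b=a=a'$. Hence
$$|\mathbb E[\widehat G_{aa'}\Phi]|\le C\delta^2\mathbb E\Phi+C\beta_\delta\qquad(a\ne a').$$

*Off-diagonal entries.* If $x\ne y$, take $(a,a')=(x,y)$. This gives
$$\mathbb E[(V-C_2\delta^2)\varphi(V)]\le C\beta_\delta, \tag{3.2}$$
where $C_2$ does not depend on $v_0$. Choose $v_0=(C_2+1)\delta^2$. Since $\varphi(v)\le\lambda^{-1}\exp(\lambda(v-v_0))$, the function $(v-C_2\delta^2)\varphi(v)$ is at least $-\exp(-\lambda\delta^2)$ everywhere. It is at least $\delta^4$ for $v\ge(C_2+2)\delta^2$. Using the four values of $\omega$, we obtain
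$$\mathbb P(|G_{xy}|>C_3\delta^2)\le\beta':=C\delta^{-4}\big(\beta_\delta+\exp(-\lambda\delta^2)\big).$$

*Diagonal entries.* Now let $x=y$ and $a=a'$. Add to the good event the condition that $|G_{cc'}|\le C_3\delta^2$ for distinct $c,c'\in\tau$. On this event,
$$(B_\tau\widehat GB_\tau)_{aa}=\sum_{c\in\tau\setminus\{a\}}\widehat G_{cc}+O(\delta^2)\qquad(a\in\tau).$$
Therefore, for every $a$,
$$\mathbb E[\widehat G_{aa}\Phi]=m^2\sum_cS_{ac}\,\mathbb E[\widehat G_{cc}\Phi]+O(\delta^2\mathbb E\Phi+\beta').$$
Inverting $I-m^2S$ by (2.1) gives (3.2), with a new $C_2$ and with $\beta'$ in place of $\beta_\delta$. We conclude as before. ∎

## 4. A column of the resolvent does not concentrate around a ridge

**Lemma 6.** *There is $\delta_1\in(0,1]$, depending only on $d$ and $\kappa$, such that for every $k\ge2$, all $n\ge n_0(k)$ and all $L_0(k)\le L\le N$,*
$$\mathcal E(L)\le C_k\big(\theta^k+\theta^{-2}\beta_{\delta_1}(L)\big).$$

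*Proof.* Put $r_{\rho y}=T_{\rho y}/\theta$ and $\psi(r)=\min(r,r^k)$, and define
$$\mathcal T=\max_{\rho,y}\mathbb E[r_{\rho y}\psi(r_{\rho y})].$$
Since $\mathcal E\le\mathcal T$, it suffices to bound $\mathcal T$. As $\psi$ is increasing, $r'\psi(r)\le r\psi(r)+r'\psi(r')$. Thus, for all indices,
$$\mathbb E[T_{\rho'y'}\psi(r_{\rho y})]\le2\theta\mathcal T. \tag{4.1}$$
Also $1/n+1/L\le2\theta^2$, because $L\le N\le n^d$.

Fix $\rho$ and $y$. Let $u=G\mathbf 1_y$ be the $y$-th column of $G$, and write $r=r_{\rho y}$ and $\Psi=\psi(r)$.

Call a nonnegative vector *spread* if it is bounded entrywise by $C$ times a convex combination of the vectors $\alpha^{\rho'}$. A spread vector $w$ has entries $O(1/n)$, and by (4.1),
$$\sum_bw_b\,\mathbb E[|u_b|^2\Psi]\le C\theta\mathcal T. \tag{4.2}$$
By (2.2), $S$ maps nonnegative vectors of bounded mass to spread vectors.

**Step 1: reduction to a quadratic form.** We have $S^J\alpha^\rho\le N^{-1}+S|S^{J-1}\alpha^\rho-N^{-1}|$ entrywise. By (2.1), (2.2), (4.1) and the Ward identity, we can fix a constant $J$ such that
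$$\sum_b(S^J\alpha^\rho)_b\,\mathbb E[|u_b|^2\Psi]\le L^{-1}\mathbb E[\operatorname{Im}G_{yy}\,\Psi]+\tfrac14\theta\mathcal T. \tag{4.3}$$
Let $w=\sum_{j=0}^{J-1}|m|^{2j}S^j\alpha^\rho$ and $W=\operatorname{diag}(w)$. Then $\mathcal S[W]=\operatorname{diag}(Sw)+W'$, where $W'$ is symmetric, has zero diagonal, and satisfies $\sum_{c'}|W'_{cc'}|\le d(Sw)_c$. Put $Y=W+|m|^2W'$. Then
$$T_{\rho y}=u^*Yu-|m|^2u^*\mathcal S[W]u+|m|^{2J}\sum_b(S^J\alpha^\rho)_b|u_b|^2. \tag{4.4}$$

Let $Z=YM$. By (2.3), the absolute row sums and column sums of $Z$ form spread vectors, and $\sum_b|Z_{bb}-mw_b|\le C/n$. From (2.4) and (2.5),
$$\mathbb E[u^*Yu\,\Psi]=\mathbb E[u^*Z\mathbf 1_y\Psi]+\sum_{e,b}Z_{eb}\,s\sum_{\tau\ni b}\mathbb E\Big[F_{eb\tau}\Psi-\overline{u^\tau_e}\,(B_\tau u^\tau)_bD_\tau\Psi\Big], \tag{4.5}$$
where
$$F_{eb\tau}=\overline{u_e}\,(B_\tau GB_\tau u^\tau-mB_\tau^2u)_b+\overline{(GB_\tau u^\tau)_e}\,(B_\tau u^\tau)_b .$$
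Write $|u|_\tau=\max_{c\in\tau}|u_c|$ and $\Xi=|u_e|^2+|u|_\tau^2$. By (4.2),
$$\sum_{e,b}|Z_{eb}|\,s\sum_{\tau\ni b}\mathbb E[\Xi\Psi]\le C\theta\mathcal T. \tag{4.6}$$

For the term $(e,b,\tau)$, the good event is that all entries of $\widehat G$ indexed by $\tau\cup\{e,y\}$ have modulus at most $\delta_1$, and that $T_{\rho'y}\le10L^{-2\varepsilon}$ for all $\rho'\subset b$. Since $\psi(r)\le r$ and $\psi$ is $k$-Lipschitz, each term in (4.5) is $k/\theta$ times a tame variable. The complements of the good events therefore cost at most $C_k\theta^{-1}\beta_{\delta_1}$ in the estimates below.

**Step 2: the terms $F_{eb\tau}$.** On the good event, (2.7) gives $u^\tau_c=u_c+O(t|u|_\tau)$ for $c\in\tau\cup\{e\}$. Hence
$$F_{eb\tau}=\overline m\,\overline{(B_\tau u)_e}\,(B_\tau u)_b+O((\delta_1+t)\Xi).$$
By (4.6), the error contributes at most $C(\delta_1+t)\theta\mathcal T$, with $C$ independent of $k$.

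The main term vanishes unless $e\in\tau$. If $e\ne b$, at most one cell contains both. So the main terms sum to $|m|^2u^*\mathcal S[W]u$ plus a quadratic form in $u$ whose coefficients have absolute sum $O(1/n)$. The former cancels in (4.4).

The remaining quadratic form, the term $u^*Z\mathbf 1_y$, and the term $L^{-1}\operatorname{Im}G_{yy}$ in (4.3) are each at most $C\theta^2$ times an average of products of at most two entries of $G$. Their joint contribution is at most
$$C\theta^2\mathbb E\Psi+C\theta\mu\le\tfrac14\theta\mathcal T+C_k\theta^{k+1}+C\theta\mu .$$
Here we distinguished $r\ge4C\theta$ from $r<4C\theta$.

**Step 3: the derivative terms.** Let $r_*=\max_{c\in\tau}r_{\rho c}$. The triangle inequality in $\ell^2(\alpha^\rho)$, applied to $u^\tau-u=\pm tGB_\tau u^\tau$, shows that on the good event
$$|\sqrt{r^\tau}-\sqrt r|\le Ct|u|_\tau\sqrt{r_*},\qquad |u|_\tau\le2 .$$
The function $g(\sigma)=\psi(\sigma^2)$ satisfies $g'(\sigma)\le2kg(\sigma)/\sigma$ and $g(2\sigma)\le4^kg(\sigma)$, and $g(\sigma)/\sigma^2$ is nondecreasing.

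Fix $R\ge2$. For large $n$, both $\sqrt r$ and $\sqrt{r^\tau}$ are at most $\sigma_+=2\max(\sqrt r,\sqrt{r_*}/R)$. So $|D_\tau\Psi|\le C_k|u|_\tau\sqrt{r_*}\,g(\sigma_+)/\sigma_+$. Considering the two possible values of $\sigma_+$, we find
$$|D_\tau\Psi|\le C_k|u|_\tau\Big(R\,\Psi+R^{-1}\sum_{c\in\tau}\psi(r_{\rho c})\Big). \tag{4.7}$$

Let $\chi=\max_{c\in\tau\setminus\{b\}}|u_c|$. On the good event,
$$|u_e^\tau(B_\tau u^\tau)_b|\,|u|_\tau\le C\big(|u_e|\chi(|u_b|+\chi)+t\Xi\big)\le C\Xi .$$
Put $\chi_b^2=s\sum_{\tau\ni b}\chi^2$. The condition on $T$ in the good event gives $\chi_b\le CL^{-\varepsilon}$. By Cauchy–Schwarz,
$$s\sum_{\tau\ni b}|u_e|\chi(|u_b|+\chi)\le|u_e||u_b|\chi_b+|u_e|\chi_b^2\le CL^{-\varepsilon}\big(|u_e|^2+|u_b|^2+\chi_b^2\big).$$
By (4.6), the first part of (4.7) thus contributes at most $C_kR(L^{-\varepsilon}+t)\theta\mathcal T$. The second part contributes at most
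$$\frac{C_k}R\sum_{e,b}|Z_{eb}|\,s\sum_{\tau\ni b}\ \sum_{c\in\tau}\ \sum_{c'\in\tau\cup\{e\}}\mathbb E\big[|G_{c'y}|^2\psi(r_{\rho c})\big]. \tag{4.8}$$

**Step 4: averaging over $y$.** Choose $(\rho,y_0)$ attaining $\mathcal T$. Delete from $y_0$ a vertex that is not in $\rho$, and call the resulting ridge $\rho_0$. Let
$$\mathcal Y=\{\rho_0\cup\{j\}:\ j\notin\rho\cup\rho_0\}.$$
Permutations of $[n]$ act by signed permutation matrices that preserve $P$ and permute the $B_\tau$. Hence $\mathbb E[T_{\rho y}\psi(r_{\rho y})]=\theta\mathcal T$ for every $y\in\mathcal Y$.

Average all the preceding estimates over $y\in\mathcal Y$. The matrix $Z$ does not depend on $y$, and the average of $|G_{c'y}|^2$ is at most $2T_{\rho_0c'}$. By (4.1), the average of (4.8) is at most $C_k\theta\mathcal T/R$.

Collecting terms and dividing by $\theta$,
$$\mathcal T\le\Big(\tfrac12+C\delta_1+\frac{C_k}R+C_kR(L^{-\varepsilon}+t)\Big)\mathcal T+C_k\big(\theta^k+\theta^{-2}\beta_{\delta_1}\big).$$
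Choose $\delta_1$ small, independently of $k$. Then choose $R$ large, and finally $L_0$ and $n_0$ large, so that the coefficient of $\mathcal T$ on the right is at most $3/4$. ∎

## 5. Induction on the scale

Fix $\delta_*\le\delta_1$ with $C_1\delta_*\le1/2$, and put $R_0=1+\delta_*/6$.

**Proposition 7.** *Suppose $np(1-p)/\log n\to\infty$. For every sufficiently large $D$ there are $L_0,n_0$ such that for $n\ge n_0$ and $L\ge L_0$,*
$$\pi_{\delta_*/2}(L)\le L^{-D},\qquad \mathcal E(L)\le L^{2-D},\qquad \beta_{\delta_*}(L)\le L^{-D}. \tag{5.1}$$
*In the setting of Theorem 2, with $\kappa\le|E|\le2-\kappa$, there is $\zeta=\zeta(D)>0$ such that (5.1) holds for $L_0\le L\le n^\zeta$, and $\pi_\Gamma(L)\le L^{-D}$ for all $L\ge L_0$.*

*Proof.* For $\eta\ge4/\delta_*$ all three quantities in (5.1) vanish. We descend in steps of ratio $R_0$. Suppose (5.1) holds at all scales at least $R_0L$, where $L_0\le L\le4N/\delta_*$.

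Take $D$ with $\varepsilon(D-2)\ge3$, and take $L_0\ge R_0^D$, so that $L^{\varepsilon}\ge R_0$. Lemma 4 gives
$$\beta_{\delta_*}(L)\le6(R_0L)^{-D}+2L^{(1+\varepsilon)(2-D)}+C\sum_{j\ge1}2^{6j}(2^jL)^{-D}\le CR_0^{-D}L^{-D},$$
with $C$ independent of $D$.

Apply Lemma 5 with $\delta=\delta_*$ and $\lambda=\delta_*^{-2}(D+1)\log L$. Condition (3.1) holds for large $L_0$ and $n_0$, because
$$\exp(C_1\lambda t)\le L^{C_Dt}\le L^\varepsilon,\qquad \lambda t^2\le\frac{C_D\log L}{np(1-p)}\longrightarrow0 . \tag{5.2}$$
We obtain
$$\pi_{\delta_*/2}(L)\le C(R_0^{-D}+L^{-1})L^{-D}.$$
This proves the first and third bounds in (5.1) once $D$ is large. For $L\le N$, the second follows from Lemma 6 with $k\ge D/(6\varepsilon)$, since $\theta^{-2}\le L$. For $L\ge N$ it is trivial.

Now consider the setting of Theorem 2, where $N=n$. We use the local law of Alt, Ducatez and Knowles [ADK1, Theorem 4.2], which in this setting implies the following.

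> Fix $\kappa,\zeta,D'>0$, and let $a_x=\sum_yH_{xy}^2$. With probability $1-O(n^{-D'})$, for all $\kappa\le|E|\le2-\kappa$ and $n^{-1+\zeta}\le\eta\le1$,
> $$\max_{x,y}\Big|G_{xy}+\frac{\delta_{xy}}{z+a_xm}\Big|=o(1).$$

In this domain $|z+am|\ge\gamma$ for all $a\ge0$. We can therefore fix $\Gamma$ such that $\pi_\Gamma(L)\le L^{-D}$ for all $L\ge n^\zeta$. Since $d=1$, we have $T_{\rho y}=\operatorname{Im}G_{yy}/L$, and so also $\mathcal E(L)\le L^{2-D}$ for $L\ge n^\zeta$.

Bernstein's inequality for $a_x$ gives $\pi_{\delta_*/2}(L)\le n^{-\gamma'}$ for $n^\zeta\le L\le n$, where $\gamma'>0$ does not depend on $\zeta$ or $D$. Choose $\zeta$ so small that $2\zeta D\le\min(\gamma',1)$ and that $\lambda t^2\le\delta_*^2/2$ in (5.2) whenever $L\le n^\zeta$.

The induction step at scale $L$ used only the bounds on $\pi_{\delta_*/2}(R_0L)$, $\pi_\Gamma(2^jL)$ and $\mathcal E(L^{1+\varepsilon})$. It can therefore be started at $L=n^\zeta$. ∎

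Write $\|\cdot\|_k$ for the $L^k(\mathbb P)$ norm.

**Corollary 8.** *In either setting of Proposition 7, for all $k\ge1$ and $L_1>0$,*
$$\sup_{L\ge L_1}\max\|G^\bullet_{xy}\|_k\le C_{k,L_1}. \tag{5.3}$$
*For every fixed $L\ge1$,*
$$\limsup_{n\to\infty}\max\|\widehat G_{xy}\|_k\le C_kL^{-\varepsilon/4}. \tag{5.4}$$
*Both bounds are uniform in the admissible $E$.*

*Proof.* The first bound follows from part 2 of Lemma 4 and $\pi_\Gamma(L)\le L^{-D}$, with $D>k$.

For the second we may assume $L$ is large. Set $\delta^{(0)}=\delta_*$ and $\delta^{(j+1)}=C_1(\delta^{(j)})^2$. Apply Lemma 5 repeatedly with $\lambda=L^\varepsilon$, as long as $\delta^{(j)}\ge L^{-\varepsilon/4}$. Condition (3.1) holds for large $n$. There are $O(\log\log L)$ steps. Since $C_1\delta^{(j)}=(C_1\delta_*)^{2^j}$, the product of the losses $C(\delta^{(j)})^{-8}$ is at most $L$. Hence
$$\limsup_{n\to\infty}\pi_{L^{-\varepsilon/4}}(L)\le C_DL^{2-D}$$
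for every large $D$. Now use (5.3) and Cauchy–Schwarz. ∎

**Proof of Theorem 3.** The moment bound is (5.3). For the probability bound we may assume $L$ is large. Start from (5.1) and apply Lemma 5 finitely many times along the sequence $\delta^{(j)}$, with $\lambda=(\delta^{(j)})^{-2}D\log L$. Condition (3.1) holds as in (5.2).

Finally, if $v$ is a unit eigenvector with eigenvalue within $\eta$ of $E$, then $|v_x|^2\le2\eta\operatorname{Im}G_{xx}(E+i\eta)$. Take $\eta=N^{-1+\zeta/2}$ and use a union bound over $x$ and over an $\eta$-net of energies. ∎

## 6. Resolvent moments forget the geometry

From now on we work in the setting of Theorem 1 or Theorem 2. In this section $z=E_n+iL/N$ with $L\ge1$ fixed, and $o(1)$ refers to $n\to\infty$. Write $G^+=G$ and $G^-=\overline G$, and similarly for $\widehat G$ and $m$.

A *diagram* $\mathcal D$ is a finite multigraph without isolated vertices, with a sign on each edge. Loops are allowed and count twice towards the degree. The diagram is *even* if all degrees are even, and *odd* otherwise. For a labelling $\mathbf x$ of its vertices by distinct faces, set
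$$V_{\mathcal D}(\mathbf x)=\mathbb E\prod_{\text{edges }ij}\widehat G^{\pm}_{x_ix_j}.$$
Define
$$\Delta(\mathcal D)=\begin{cases}\limsup_n\ \max_{\mathbf x,\mathbf x'}|V_{\mathcal D}(\mathbf x)-V_{\mathcal D}(\mathbf x')|&\text{if }\mathcal D\text{ is even},\\[2pt] \limsup_n\ \max_{\mathbf x}|V_{\mathcal D}(\mathbf x)|&\text{if }\mathcal D\text{ is odd}.\end{cases}$$
Let $\Delta_\ell$ be the maximum of $\Delta(\mathcal D)$ over diagrams with $\ell$ edges.

**Lemma 9.** *For all $\ell,k\ge1$, $\ \Delta_\ell\le C_{\ell,k}L^{-k}$.*

*Proof.* By (5.4), $\Delta_\ell\le C_\ell L^{-\varepsilon\ell/4}$. It therefore suffices to prove $\Delta_\ell\le C_\ell\Delta_{\ell+1}$, with $C_\ell$ independent of $L$.

Let $\mathcal D$ have $\ell$ edges. Choose a half-edge $h$, at a vertex $i$ labelled $x$. After conjugating if necessary, we may write $V_{\mathcal D}=\mathbb E[\widehat G_{xy}\Phi]$, where $\widehat G_{xy}$ is the edge containing $h$.

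By (5.3), $\|G^\tau_{ab}-G_{ab}\|_k\le C_kt$. So (2.6) becomes
$$V_{\mathcal D}(\mathbf x)=\sum_bM_{xb}\,s\sum_{\tau\ni b}\ \sum_{c,e,e'\in\tau}(B_\tau)_{bc}(B_\tau)_{ee'}\,\mathbb E\big[\widehat G_{ce}G_{e'y}\Phi-G_{cy}\,\partial_{ee'}\Phi\big]+o(1).$$
Here $\partial_{ee'}$ is the derivation with $\partial_{ee'}\widehat G^\pm_{vw}=-G^\pm_{ve}G^\pm_{e'w}$. Only $c\ne b$ and $e\ne e'$ contribute.

At a cost $O(1/n)$ we replace $M_{xx}$ by $m$, and we discard all pairs $(b,\tau)$ for which $\tau$ contains a label of $\mathbf x$, except for the label $x$ when $b=x$. Call the unlabelled faces of $\tau$ *new*. In particular $c$ is new.

Now expand each $G^\pm$ as $\widehat G^\pm+m^\pm I$. There are two kinds of terms. In both, we delete $i$ if it becomes isolated.

*(a) No factor $m^\pm I$ is chosen.* The resulting diagram has $\ell+1$ edges. It has lost $h$ and gained half-edges at $c$, $e$ and $e'$.

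If $b=x$ and $\{e,e'\}=\{x,c\}$, the old degrees are unchanged and $c$ has degree two. The coefficient is $mS_{xc}$. In every other case some new vertex has odd degree: either all three added half-edges lie at new vertices, or two of them lie at different new vertices.

So these terms sum to $\mathrm{const}+O_\ell(\Delta_{\ell+1})+o(1)$. Here $\mathrm{const}$ is bounded and independent of $\mathbf x$, and it is taken to be zero when $\mathcal D$ is odd.

*(b) A factor $m^\pm I$ is chosen.* This requires $b=x$ and $x\in\{e,e'\}$. Since $e\ne e'$, at most one such factor occurs. The resulting diagram has $\ell$ edges. It is obtained by moving $h$ to $c$, and moving another half-edge $h'$ at $i$ to a new face $c'\in\tau$. The coefficient is $s\,m\,m_{h'}(B_\tau)_{xc}(B_\tau)_{xc'}$, where $m_{h'}\in\{m,\overline m\}$ is determined by the sign of $h'$.

If $\mathcal D$ has a vertex of degree one, choose $h$ there. Then there are no terms of kind (b), so $\Delta(\mathcal D)\le C_\ell\Delta_{\ell+1}$. In particular this bounds all terms of kind (b) with $c\ne c'$.

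For general $\mathcal D$, let $\mathcal D_{hh'}$ be obtained by moving $h$ and $h'$ to one common new vertex, labelled $c$. We have shown that
$$V_{\mathcal D}(\mathbf x)=\sum_{h'}m\,m_{h'}\sum_{c\notin\mathbf x}S_{xc}V_{\mathcal D_{hh'}}(\mathbf x,c)+\mathrm{const}+O_\ell(\Delta_{\ell+1})+o(1). \tag{6.1}$$

Suppose all degrees equal two. Then $\mathcal D_{hh'}$ is $\mathcal D$ with the label $x$ replaced by $c$. Fix the other labels and regard $V_{\mathcal D}$ as a function $\phi(x)$. Define $\phi$ on the boundedly many excluded faces by the first two terms on the right of (6.1). Then, on all faces,
$$\phi=m\,m_{h'}S\phi+\mathrm{const}+O_\ell(\Delta_{\ell+1})+o(1).$$
Iterating $d$ times and using (2.1) gives $\operatorname{osc}\phi\le C_\ell\Delta_{\ell+1}+o(1)$. Any two labellings are connected by at most $4\ell$ changes of a single label, passing through a labelling that shares no face with either. Hence $\Delta(\mathcal D)\le C_\ell\Delta_{\ell+1}$.

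In the remaining case, choose $i$ of degree at least three. Each $\mathcal D_{hh'}$ then has the same parity as $\mathcal D$ and one more vertex. A diagram with $\ell$ edges has at most $2\ell$ vertices, so (6.1) and downward induction on the number of vertices finish the proof. ∎

## 7. The loop equations

We now write $G(w)$ for $G(E_n+w/N)$, where $w$ ranges over a fixed compact subset of $\mathbb C\setminus\mathbb R$. By (5.3), the entries of $G(w)$ and $G^\tau(w)$ are bounded in every $L^k(\mathbb P)$.

Let $j\in\{2,4\}$. A sequence of deterministic real tensors $K=(K_{x_1\dots x_j})$ is called *null* if the following hold.

1. $\sum|K_{x_1\dots x_j}|$ is bounded.
2. For each position $i$, $\ \max_x\sum_{x_1,\dots,x_j:\ x_i=x}|K_{x_1\dots x_j}|\to0$.
3. For each partition of $\{1,\dots,j\}$ into blocks of even size, the sum of $K$ over the tuples with exactly that pattern of coincidences tends to zero.

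Permuting the positions preserves nullity. A partial trace of a null 4-tensor is a null 2-tensor.

**Lemma 10.** *If $K$ is null, then $\sum K_{ab}G_{ab}(w)$, respectively $\sum K_{abce}G_{ab}(w)G_{ce}(w')$, tends to zero in $L^2(\mathbb P)$, uniformly in $w,w'$.*

*Proof.* **Step 1: eigenvectors.** Consider
$$\mathbb E\big\langle K,(\operatorname{Im}G(iL))^{\otimes j}K\big\rangle=\sum_{\mathbf x,\mathbf y}K_{\mathbf x}K_{\mathbf y}\,\mathbb E\prod_{l=1}^j\operatorname{Im}G_{x_ly_l}(iL).$$
Pairs $\mathbf x,\mathbf y$ sharing a face contribute $o(1)$, by conditions 1 and 2. For the other pairs, $\operatorname{Im}G_{x_ly_l}=(\widehat G^+_{x_ly_l}-\widehat G^-_{x_ly_l})/(2i)$. The expectation is then a combination of diagram values, and the vertex degrees are the block sizes of the two patterns.

Odd diagrams contribute $O(\Delta_j)+o(1)$. Even diagrams are constant in the labelling up to $O(\Delta_j)+o(1)$, and the constants contribute $o(1)$ by condition 3. By Lemma 9, the displayed quantity is at most $CL^{-j-1}+o(1)$.

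Let $v_i$ be real orthonormal eigenvectors of $X$, and let $\mathcal I_R=\{i:N|\lambda_i-E_n|\le R\}$. For $L\ge R$ we have the matrix inequality
$$N\sum_{i\in\mathcal I_R}v_iv_i^T\le2L\operatorname{Im}G(iL). \tag{7.1}$$
Tensor powers preserve the order of positive semidefinite matrices. Letting first $n\to\infty$ and then $L\to\infty$, we obtain, for every fixed $R$,
$$\mathbb E\sum_{i_1,\dots,i_j\in\mathcal I_R}N^j\langle K,v_{i_1}\otimes\dots\otimes v_{i_j}\rangle^2\longrightarrow0. \tag{7.2}$$
Taking the trace of (7.1) also shows that $|\mathcal I_R|$ has bounded moments of all orders.

**Step 2: resolvents.** Let $\phi(x)=(x-w)^{-1}-(x-iL)^{-1}$ and
$$F(w)=N\sum_{i\in\mathcal I_R}\phi\big(N(\lambda_i-E_n)\big)v_iv_i^T .$$
For $|x|>R\ge1$ we have $|\phi(x)|\le(C_L/R)\cdot R/(x^2+R^2)$. By Cauchy–Schwarz, the $(a,b)$ entry of $G(w)-G(iL)-F(w)$ is at most
$$\frac{C_L}R\big(\operatorname{Im}G_{aa}(iR)\operatorname{Im}G_{bb}(iR)\big)^{1/2}.$$
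Write $m=m(E_n+iL/N)$. By Corollary 8,
$$\limsup_{n\to\infty}\max_{a,b}\|(G(w)-mI-F(w))_{ab}\|_4\le CL^{-\varepsilon/4}+C_L/R. \tag{7.3}$$

Replace each $G$ in the statement of the lemma by $mI+F$. The resulting sum tends to zero in probability. For terms containing $F$, this follows from (7.2), applied to $K$ or to a partial trace of $K$, together with the tightness of $|\mathcal I_R|$. For the term without $F$, it follows from condition 3.

By (7.3) and condition 1, the replacement error is arbitrarily small in $L^1(\mathbb P)$ if we take first $L$ and then $R$ large. Thus the original sum tends to zero in probability, uniformly in $w,w'$. It is bounded in $L^4(\mathbb P)$, so it tends to zero in $L^2(\mathbb P)$. ∎

We use the following case ($\beta=1$) of the criterion of Bourgade and Huang.

> **Theorem** ([BH, Section 1.1], bulk convergence criterion). Let $\sigma_n(w)=b_n+\sum_i(x_i-w)^{-1}$, where $b_n$ is real and $\{x_i\}$ is a finite random configuration in $\mathbb R$. Assume that $\sigma_n(w)$ has finite moments of all orders. Suppose that for every $k\ge1$, uniformly for $w_1,\dots,w_k$ in compact subsets of $\mathbb C\setminus\mathbb R$,
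> $$\mathbb E\Big[\big(\sigma_n'(w_1)+\sigma_n(w_1)^2+1\big)\prod_{l=2}^k\sigma_n(w_l)\Big]+2\sum_{j=2}^k\mathbb E\Big[\partial_{w_j}\frac{\sigma_n(w_1)-\sigma_n(w_j)}{w_1-w_j}\prod_{l\ne1,j}\sigma_n(w_l)\Big]\longrightarrow0 .$$
> Then $\sum_i\delta_{x_i}$ converges in distribution, for the vague topology, to $\mathrm{Sine}_1$ with intensity $1/\pi$.

**Proof of Theorems 1 and 2.** Let $Q=I-P$ and
$$K_{abce}=\frac sN\sum_\tau(QB_\tau)_{ab}(B_\tau)_{ce}-\frac{\delta_{ac}\delta_{be}+\delta_{ae}\delta_{bc}}{N^2}.$$
The subtracted tensor is $1/N$ times the covariance of the GOE.

We claim that $K$ is null. Condition 1 holds because $P$ has bounded absolute row sums and $s/N$ times the number of cells is at most $1$. Condition 2 follows by permutation symmetry. For condition 3, consider the three parts of $K$:

- The tensor $\frac sN\sum_\tau B_\tau\otimes B_\tau$ has sum $1$ on each of the patterns $a=c\ne b=e$ and $a=e\ne b=c$. It has sum $0$ on the other two even patterns.
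- The GOE tensor has the same sums, up to $O(1/N)$.
- In $\frac sN\sum_\tau PB_\tau\otimes B_\tau$, an even pattern forces $a\in\tau$. Such terms have total weight $O(1/n)$, since the entries of $P$ are $O(1/n)$.

This proves the claim. The 2-tensor $P/N$ is also null, since its trace is $d/n$.

Let $g(w)=N^{-1}\operatorname{Tr}G(w)$. Lemma 10 gives, with errors tending to zero in $L^2(\mathbb P)$,
$$\frac sN\sum_\tau\operatorname{Tr}\big(QB_\tau G(w)B_\tau G(w)\big)=g(w)^2+g'(w)+o(1), \tag{7.4}$$
$$\frac sN\sum_\tau\operatorname{Tr}\big(QB_\tau G(w)\big)\operatorname{Tr}\big(B_\tau G(w')\big)=2\,\frac{g(w)-g(w')}{w-w'}+o(1). \tag{7.5}$$
The errors are uniform on compact sets, so by Cauchy's formula (7.5) may be differentiated in $w'$.

Since $QX=QH$, we have $QHG=Q+zQG$. Applying Lemma 10 to $P/N$ gives
$$N^{-1}\operatorname{Tr}(QHG(w))=1+Eg(w)+o(1). \tag{7.6}$$

Let $\Phi=\prod_{l=2}^kg(w_l)$. By (2.5),
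$$\mathbb E\big[N^{-1}\operatorname{Tr}(QHG(w_1))\,\Phi\big]=\frac sN\sum_\tau\mathbb E\,D_\tau\big[\operatorname{Tr}(QB_\tau G(w_1))\,\Phi\big].$$
The bracket on the right is a polynomial in resolvent entries whose coefficients have bounded absolute sum. After applying the product rule, (5.3) allows us to replace every $G^\tau$ by $G$ at a total cost $O(t)=o(1)$. Under this replacement, $D_\tau g(w)$ becomes
$$-N^{-1}\operatorname{Tr}(B_\tau G(w)^2)=-\partial_w\operatorname{Tr}(B_\tau G(w)).$$
Using (7.4)–(7.6), we obtain, uniformly on compact sets,
$$\mathbb E\Big[\big(1+Eg(w_1)+g(w_1)^2+g'(w_1)\big)\Phi\Big]+2\sum_{j=2}^k\mathbb E\Big[\partial_{w_j}\frac{g(w_1)-g(w_j)}{w_1-w_j}\prod_{l\ne1,j}g(w_l)\Big]\longrightarrow0 .$$
By taking linear combinations of these identities, we may replace each factor $g(w_l)$, $l\ge2$, by $g(w_l)+E/2$. Now put
$$\sigma_n(w)=\frac{g(w/\nu)+E/2}{\nu}=\frac{E}{2\nu}+\sum_i\frac1{N\nu(\lambda_i-E_n)-w}.$$
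Since $1+Eg+g^2=(g+E/2)^2+\nu^2$, rescaling gives exactly the hypothesis of the Bourgade–Huang criterion. This proves convergence to $\mathrm{Sine}_1$.

Finally, the number of points in any bounded interval has bounded moments of all orders, by (7.1). By uniform integrability, the correlation functions converge as well. ∎
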